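# A tight approximation for submodular max-min allocation with identical valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$ we give a randomized polynomial-time $(1-1/e-\varepsilon)$-approximation for max-min allocation among any number of players who share a monotone submodular valuation. The best previous ratio was $2/5$. The constant $1-1/e\approx0.632$ is optimal.

## 1. Introduction

We are given a set $J$ of $n$ items, a number $m$ of players, and a value oracle for a monotone submodular function $f$ with $f(\emptyset)=0$. The goal is to partition $J$ into $A_1,\dots,A_m$ so as to maximize $\min_i f(A_i)$. The optimum, OPT, is also called the maximin share of $f$.

**Previous results.** Krause, Rajagopal, Gupta and Guestrin [10] obtained a ratio of about $0.21$. This was improved to $1/3$ by Ghodsi et al. [6], to $10/27$ by Ben Uziahu and Feige [2], and to $2/5$ by Boehmer [3]. To our knowledge, $2/5$ is the best known ratio.

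The ratio $1-1/e-\varepsilon$ was known in two special cases: a constant number of players (Chekuri, Vondrák and Zenklusen [5]), and items that are all small compared with OPT (Chekuri, Kulkarni, Mehta and Vondrák [4]). Achieving $1-1/e+\varepsilon$ is NP-hard [8] and requires exponentially many value queries [12]. As noted in [3], these lower bounds hold for identical valuations.

We close the gap.

**Theorem 1.** *For every fixed $\varepsilon>0$ there is a randomized polynomial-time algorithm in the value-oracle model that, with high probability, returns a partition with*
$$\min_i f(A_i)\ge(1-1/e-\varepsilon)\,\mathrm{OPT}.$$

There is no restriction on the number of players or on item values. The exponent of the running time depends on $\varepsilon$ and is very large.

**Outline.** We compute a fractional solution of value about $1-1/e$ in which no two important items often occur together (Section 4). Such a solution can be rounded with almost no loss in value, but the rounding serves only *almost all* players (Section 3).

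To serve everyone, we set aside a small reserve of items (Section 5). Because $1-1/e<2/3$, each optimal bundle either contains one item that satisfies a player with help from the reserve, or can spare any one of its items. Bundles of the first kind let us repair rounding failures. Bundles of the second kind produce a surplus that pays for their own failures (Section 6).

**Borrowed ideas.** We use continuous greedy [15], its multi-objective form [5], and multiplicative weights [1]. The rounding is in the tradition of the Rödl nibble, in the fractional and random-greedy forms of Kahn [7] and Spencer [14]. Its analysis uses an iteration in the style of Lanford [11]. We also use Kleitman–Winston fingerprints [9] and the idea of absorption [13].

## 2. Preliminaries

Fix $0<\varepsilon\le10^{-3}$, and put $\rho=1-1/e$ and $b=\lceil3/\varepsilon\rceil$. Call a set *good* if its value is at least $\rho-10\varepsilon$. Write $f(S\mid T)=f(S\cup T)-f(T)$, and $y(S)=\sum_{j\in S}y_j$ for a vector $y$.

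**Proposition 2.** *Suppose $f\le1$, no single item is good, and $J$ has a partition into $m$ sets of value $1$. Then $m$ disjoint good sets can be found in polynomial time with probability at least $1/2$.*

*Proof of Theorem 1 from Proposition 2.* Assume $n\ge m$, and let $v$ be the $m$-th largest singleton value. Then $v\le\mathrm{OPT}\le nv$, so we may assume $v>0$ and guess $T\in[(1-\varepsilon)\mathrm{OPT},\mathrm{OPT}]$. Replace $f$ by $\min(1,f/T)$. Give each good item to a player of its own; each such item spoils at most one set of an optimal partition. Apply Proposition 2 repeatedly to the remaining instance, keep the best result, and rescale $\varepsilon$. ∎

From now on we work under the hypotheses of Proposition 2. A *bundle* always means a part of one fixed, unknown partition into sets of value $1$.

To *guess* means to try polynomially many possibilities and check the final output. Expectations are estimated by sampling, to inverse-polynomial accuracy and with exponentially small failure probability. We suppress these failures.

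For $y\in\mathbb R_{\ge0}^J$, let $R(y)$ contain each $j$ independently with probability $1-e^{-y_j}$. The union of independent copies of $R(y)$ and $R(y')$ is distributed as $R(y+y')$. Put
$$F(A,y)=\mathbb E f(A\cup R(y)).$$
This function is monotone and submodular in $A$. We use three standard facts.

**(F1)** We have $\partial_jF(A,y)=\mathbb E f(j\mid A\cup R(y))$, and $F(A,\cdot)$ is concave along nonnegative directions. Hence $\nabla F(A,y)\cdot y\le1$, and $F(A,ty)\ge tF(A,y)$ for $t\in[0,1]$.

**(F2)** If an independent random set $T$ has $\Pr[j\in T]\le v_j$ for all $j$, then
$$\nabla F(A,y)\cdot v\ \ge\ \mathbb E f(T\mid A\cup R(y))\ \ge\ \mathbb E f(A\cup T)-F(A,y).$$
Thus $F(A,tv)\ge(1-e^{-t})\,\mathbb Ef(A\cup T)$. If $v$ lies in an explicitly given polytope $\mathcal P\subseteq[0,1]^J$, then continuous greedy [15], run for constant time $t$, finds $y\in t\mathcal P$ with $F(A,y)\ge(1-e^{-t})\,\mathbb Ef(A\cup T)-\varepsilon$.

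**(F3)** Let $\Psi$ be monotone submodular with values in $[0,1]$, and fix an order of $J$. The *increments* of a set $S$ are $\omega_j=\Psi(S_{\le j})-\Psi(S_{<j})$. They satisfy $\omega(J)\le1$ and $\Psi(S\setminus X)\ge\Psi(S)-\omega(X)$ for all $X$. If $S$ contains items independently and each possible item has all marginal values at most $\delta$, then $\operatorname{Var}\Psi(S)\le\delta$.

The last statement follows from the Efron–Stein inequality $\operatorname{Var}Z\le\sum_i\mathbb E(Z-Z_i)^2$, where $Z_i$ is any function not depending on the $i$-th independent input.

## 3. Plans and their rounding

Let $\eta>0$ be a small constant. Put $\delta=\eta\varepsilon^2/1000$ and $K=\lceil2/(\eta\delta)\rceil$, and let $\kappa>0$ be much smaller.

A *configuration* $c=(B_c,y_c)$ consists of a *core* $B_c\subseteq J$ and a vector $y_c\in[0,\kappa]^J$. A *class* is a list of configurations with weights $x_c\ge0$. Its *weight* is $W=\sum x_c$ and its *load* is $\sum x_c(\mathbf 1_{B_c}+y_c)$. We use two kinds of class.

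* In a **spread** class, every $(B,y)$ has $|B|\le K$, $F(B,y)\ge\rho-4\varepsilon$, and $f(j\mid B)\le\delta$ whenever $y_j>0$. The class comes with a vector $w\ge0$ such that $w(J)\le W$ and
$$\sum_{c:\ i,j\in B_c}x_c\le\kappa(w_i+w_j)\qquad(i\ne j).\tag{1}$$
Its *yield* is $W$.
* In a **$\zeta$-sparse** class, every $(B,y)$ has $|B|\le b$. If $\zeta>0$, we require $\Pr[f(B\cup R(y))<\rho]\le\zeta/1000$. If $\zeta=0$, we require that $B$ is good and $y=0$. Its *yield* is $(1-\zeta)W$.

A *plan* consists of at most seven classes and a list of nonnegative vectors called *requests*. Its load is the sum of the class loads and the requests. Its *sparse load* is $\sum x_c\mathbf 1_{B_c}$, summed over the sparse classes.

**Lemma 3 (rounding).** *Fix $\eta$ and $\sigma\le1/(10b)$, and let $\kappa$ be sufficiently small. Consider a plan whose load is at most $1-2\eta$ and whose sparse load is at most $\sigma$ at each item. Assume $\sigma\le\varepsilon\zeta/1000$ for each nonzero $\zeta$ that occurs. Let $H\subseteq J$ and $s\ge1/\kappa$ be such that the total weight and $\operatorname{load}(H)$ are at most $2s$.*

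*In polynomial time we can sample disjoint sets, each belonging to a class or a request, with the following properties.*

*(a) A class of weight $W$ and yield $Y$ receives at least $Y-\eta(W+1/\kappa)$ good sets with probability at least $0.98$.*

*(b) For each $N\subseteq H$, with probability at least $1-\eta$ the sets use at most $\operatorname{load}(N)+\eta s$ items of $N$.*

*(c) A request $y$ receives $R\setminus X$, where $R\sim R(y)$ and $X$ is independent of $R$. Moreover $\Pr[j\in X]\le\sigma$, and $\operatorname{Var}\omega(X)\le b\|\omega\|_\infty\,\omega(J)$ for every fixed $\omega\ge0$.*

*Proof.* In this proof $o(1)$ refers to $\kappa\to0$ with $\varepsilon,\eta,\sigma$ fixed, uniformly over instances.

**Step 1: cleaning.** Delete all configurations with $y_c(H)>\sqrt\kappa\,s$. Their weight is at most $2/\sqrt\kappa$. Split sparse configurations into copies so that $x_c\le1/2$.

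Let $M_{ij}=2\sum x_c$, summed over sparse $c$ with $i,j\in B_c$. The row sums of $M$ are at most $2b\sigma\le1/5$. So $\Gamma=(I-M)^{-2}$ is symmetric and nonnegative, with row sums at most $2$. Call distinct items $i,j$ *close* if $\Gamma_{ij}>\kappa^{1/4}$. Each item is close to at most $2\kappa^{-1/4}$ others.

In each spread class, delete the configurations whose core contains a close pair or an item with $w_i>\kappa^{-1/2}$. By (1) and the load bound, their weight is at most $(2\kappa^{3/4}+\sqrt\kappa)W$. Afterwards, any two items lie together in spread cores of total weight at most $14\sqrt\kappa$. Each class has lost weight $o(W+1/\kappa)$.

**Step 2: sparse cores.** Propose each sparse $c$ independently with probability $2x_c$. Let $\xi_c\ge1/2$ be the probability that no other proposed core meets $B_c$. If $c$ is proposed and no other proposed core meets $B_c$, accept $c$ with probability $1/(2\xi_c)$. Thus $c$ is accepted with probability exactly $x_c$. Let $X$ be the union of the accepted cores, which are disjoint.

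Switching off the proposal of $c$ affects only $c$ and at most $b$ other proposed configurations, all meeting $B_c$. Efron–Stein and Cauchy–Schwarz therefore give, for any $a_c\ge0$,
$$\operatorname{Var}\sum_{c\text{ accepted}}a_c\le(b+1)\sum_c2x_c\Big(a_c^2+\sum_{c':\,B_{c'}\cap B_c\ne\emptyset}2x_{c'}a_{c'}^2\Big)\le6b\sum_cx_ca_c^2.\tag{2}$$
Taking $a_c=\omega(B_c)$ gives the variance bound in (c).

For every set $S$ we also have
$$\Big|\Pr[S\cap X=\emptyset]-\prod_{j\in S}\Pr[j\notin X]\Big|\le\sum_{\{i,j\}\subseteq S,\ i\ne j}\Gamma_{ij}.\tag{3}$$
Indeed, whether $i\in X$ is decided by exploring the component of $i$ in the hypergraph of proposed cores. This component contains $l$ with probability at most $((I-M)^{-1})_{il}$. Explore the components of the items of $S$ in independent copies of the experiment. Couple these with a single experiment by taking each coin from the first exploration that needs it. The outcomes agree unless two of the independent components meet. For $i$ and $j$ this has probability at most $\Gamma_{ij}$.

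**Step 3: labels.** Put $d_j=\eta+\sum_cx_cy_{cj}$. Independently, give each item $j$ one label:

* request $y$, with probability $1-e^{-y_j}$ for each request;
* *pool*, with probability $d_j$;
* *core*, with the remaining probability.

A request receives its labelled items outside $X$. This proves (c).

**Step 4: spread cores.** Initially an item is *free* if it is labelled core and lies outside $X$. Let $q_j(0)$ be the probability of this. Let $\ell_j$ be the weight of the spread cores containing $j$, and put $q_j(t)=q_j(0)-t\ell_j$. The load bound gives $q_j(t)\ge\eta$ on $[0,1]$.

During $[0,1]$, propose copies of each spread $c$ by an independent Poisson process of rate $x_c/\prod_{j\in B_c}q_j(t)$. Accept a copy if its whole core is free. Those items then cease to be free.

We will need to analyse this process under slightly perturbed labels, with the rates unchanged. Call a law of the labels *admissible* if it is independent of the other randomness and, for some item $j_0$, its restriction to each $S\not\ni j_0$ is within total variation distance $2|S|\kappa$ of the true law. Call $S$ *separated* if it contains no close pair and avoids $j_0$. For the true law no $j_0$ is needed.

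*Claim 1. Under an admissible law, for fixed $h$, all $t\in[0,1]$, and all separated $S$ with $|S|\le h$,*
$$\varphi_S(t):=\frac{\Pr[S\text{ is free at time }t]}{\prod_{j\in S}q_j(t)}=1+o(1).$$

At $t=0$ this follows from (3). Differentiation gives
$$\varphi_S'=\varphi_S\sum_{j\in S}\frac{\ell_j}{q_j}-\sum_{c:\,B_c\cap S\ne\emptyset}\frac{x_c\,\varphi_{S\cup B_c}}{\prod_{j\in S\cap B_c}q_j}.$$
Among the $c$ meeting $S$, those that meet it twice or make $S\cup B_c$ non-separated have total weight $O(\kappa^{-1/4}\sqrt\kappa)=o(1)$. Every other such $c$ meets $S$ in one item $j$ and contributes $x_c(\varphi_S-\varphi_{S\cup B_c})/q_j$.

Take any sequence of instances with $\kappa\to0$. Let $D_h(t)$ be the limit superior of $\sup|\varphi_S(t')-1|$, taken over $t'\le t$ and separated $S$ of size at most $h$. Always $D_h\le\eta^{-h}$. If $D_h(t_0)=0$ for all $h$, the reverse Fatou lemma gives
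$$D_h(t)\le\frac{2h}{\eta}\int_{t_0}^tD_{h+K}(t')\,dt'.$$
Iterating $a$ times,
$$D_h(t)\le\eta^{-h-aK}\,\frac{(2(t-t_0)/\eta)^a}{a!}\prod_{i<a}(h+iK).$$
This tends to $0$ as $a\to\infty$ if $t-t_0\le\eta^{K+1}/(4K)$. That length does not depend on $h$, so finitely many such intervals prove Claim 1.

*Claim 2. Let $0\le a_c\le2\sqrt\kappa$ and $\sum x_ca_c\le2$. Under an admissible law, the sum of $a_c$ over all accepted copies differs from $\sum x_ca_c$ by $o(1)$ in $L^2$.*

For sparse copies use (2). For spread copies, the sum is a martingale of variance at most $\eta^{-K}\sum x_ca_c^2=o(1)$, plus the integral over $[0,1]$ of
$$\sum_cx_ca_c\,\frac{\mathbf 1[B_c\text{ is free at time }t]}{\prod_{j\in B_c}q_j(t)}.$$
Cores containing $j_0$ contribute $o(1)$, and we omit them. For a fixed $c$, the $c'$ whose cores meet $B_c$ or contain an item close to it satisfy $\sum x_{c'}a_{c'}=O(\kappa^{-1/4}\sqrt\kappa)$. For all other $c'$, apply Claim 1 to $B_c\cup B_{c'}$. Writing $\mu$ for the spread part of $\sum x_ca_c$, the integrand has mean $\mu+o(1)$ and second moment $\mu^2+o(1)$. This proves Claim 2.

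In particular, with $a_c=1/(W+1/\kappa)$ on one class, that class has $W\pm o(W+1/\kappa)$ accepted copies, both in expectation and with probability $1-o(1)$.

**Step 5: distributing the pool.** Say that $j$ is *overloaded at time $t$* if the sum of $y_{cj}$, over all accepted sparse copies and all spread copies accepted before $t$, exceeds $d_j-\kappa$. Sparse copies have acceptance time $0$.

Independently, assign each pool item $j\notin X$ to at most one accepted copy. A copy of $c$ gets it with probability $(1-e^{-y_{cj}})/d_j$, provided $j$ is not overloaded at the copy's acceptance time. These probabilities sum to at most $1$. Each accepted copy outputs its core together with its assigned items.

**Proof of (a).** Fix $c=(B,y)$ and let $Q$ be the pool. Let $R$ be an auxiliary set containing each $j\in Q$ independently with probability $(1-e^{-y_j})/d_j$. Unconditionally, $R\sim R(y)$. Given Steps 2–4, the items assigned to a copy of $c$ are distributed as $R$ with $X$ and the then-overloaded items removed.

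Suppose first that $c$ is spread. The function $\Psi(Q)=\mathbb E[f(B\cup R)\mid Q]$ is monotone submodular with marginals at most $\kappa/\eta$. Let $\omega$ be its increments on $Q$. By (F3) and (2), with probability $1-o(1)$,
$$\Psi(Q)\ge\rho-4\varepsilon-o(1)\quad\text{and}\quad\omega(X)\le\sigma+o(1).$$

Let $V$ be the set of items overloaded at time $1$. We claim $\mathbb E\,\omega(V)=o(1)$. Fix $j$ with $\mathbb E\omega_j>0$, and tilt the probability space by a density proportional to
$$\mathbf 1[j\in R]\,f(j\mid B\cup R_{<j}).$$
The conditional expectation of this expression given the labels is $\omega_j$. It is nonincreasing in $\mathbf 1[i\in R]$ for $i\ne j$, so the tilted probability of $i\in R$ is at most $\kappa$. Given $R$, the labels remain independent, and conditioning on $i\notin R$ changes the law of the label of $i$ by at most $\kappa$. Hence the tilted law is admissible, with $j_0=j$.

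Claim 2, applied with $a_{c'}=y_{c'j}$, shows that $j\in V$ has tilted probability $o(1)$. So $\mathbb E[\omega_j\mathbf 1_{j\in V}]=o(1)\,\mathbb E\omega_j$. Summing over $j$ gives $\mathbb E\,\omega(V)=o(1)$.

Thus, at any fixed time and with probability $1-o(1)$, the past is such that a copy of $c$ accepted then would have conditional expected value at least $\rho-6\varepsilon$. Proposals are independent of the past and have rate at most $\eta^{-K}x_c$. So the expected number of copies accepted when this fails is $o(x_c)$.

Every other accepted copy fails to be good with probability at most $\delta/\varepsilon^2=\eta/1000$, by (F3) and Chebyshev's inequality. Markov's inequality now gives (a) for spread classes.

Suppose next that $c$ is $\zeta$-sparse with $\zeta>0$; the case $\zeta=0$ is immediate. Condition on $c$ being proposed. This changes each sum defining overload at time $0$ by at most $(b+1)\kappa$. So each $j\notin B$ lies in $X$ or is overloaded with probability at most $2\sigma+o(1)$, independently of $R$. By (F3) and Markov's inequality, $c$ is accepted but not good with probability at most
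$$2x_c(\zeta/1000+3\sigma/\varepsilon)\le0.008\,\zeta x_c.$$
Another application of Markov's inequality gives (a).

**Proof of (b).** The number of items of $N$ labelled by requests has mean at most the requests' load on $N$ and variance at most $2s$. Given Steps 2–4, the number of assigned pool items of $N$ is a sum of independent indicators. Its mean is at most the sum, over accepted copies, of
$$Y_c=\sum_{j\in N\cap Q}y_{cj}/d_j.$$
Here $\mathbb E|Y_c-y_c(N)|\le\sqrt{\kappa y_c(N)/\eta}=o(1)(1+y_c(N))$. Proposals are independent of the labels, and $c$ is proposed $O(x_c)$ times in expectation. So replacing each $Y_c$ by $y_c(N)$ causes expected total error $o(s)$. Finally apply Claim 2 with $a_c=(|B_c\cap N|+y_c(N))/s$. ∎

## 4. Computing plans

We describe fractional solutions using the unknown bundles, and then replace them by classes we can compute. Put $L_\zeta=20\lceil150\ln(1000/\zeta)\rceil$. Let $g_0\ge1/\kappa$ be a constant that is sufficiently large in terms of all the parameters so far.

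A *benchmark* is one of the following objects. In the first two types, both the benchmark and its replacement use only items of a known set $J'$.

* **(S)** A weighted family of sets $T$ with $f(T)\ge1-\varepsilon$, of total weight $W$ and load $\sum x_T\mathbf 1_T\le2$. Its *replacement* is a spread class of weight $(1-6\eta)W$, or nothing if $W<g_0$.
* **(C)** A weighted family of sets $B$ with $|B|\le b$, together with a vector $y^*\in[0,\kappa/L_\zeta]^J$ of polynomial bit length such that $F(B,y^*)\ge0.65$ for each $B$. Its load is $\sum x_B(\mathbf 1_B+L_\zeta y^*)$ and its sparse load is $\sum x_B\mathbf 1_B$. Its replacement is a $\zeta$-sparse class of the same weight.
* **(P)** A $0$-sparse class whose cores are pairs. Its replacement is another such class of the same weight.
* **(V)** A point of a known polytope in $[0,1]^J$, counted as load. Its replacement is a point of the same polytope.

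**Lemma 4 (replacement).** *Suppose a bounded number of unknown benchmarks, with known weights $O(n)$, together satisfy polynomially many known upper bounds on the load or sparse load of given item sets. In randomized polynomial time we can find replacements satisfying all these bounds up to an additive $\eta$.*

*Proof.* We use multiplicative weights [1]. Suppose that for any positive multipliers on the constraints we can find replacements whose weighted sum of left-hand sides is at most that of the benchmarks. All loads are polynomially bounded, so an average of polynomially many such answers violates each constraint by at most $\eta$. Averaging preserves every type of replacement.

The multipliers induce prices $\pi_j$ on load, which we may assume positive, and further prices on sparse load. It suffices to match the price of each benchmark separately. For (P) take the cheapest good pair. For (V) solve a linear program.

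*Type (C).* Guess $P$ with $\pi\cdot y^*\le P\le2\pi\cdot y^*$. For every $B\subseteq J'$ of size at most $b$, run continuous greedy for time $10$ on
$$\{v\in[0,\kappa/L_\zeta]^{J'}:\pi\cdot v\le P\}.$$
For each benchmark set $B$, (F2) with $T=R(y^*)$ gives a vector $y'$ with $F(B,y')\ge0.648$.

Keep the outcomes for which sampling certifies $F(B,y')\ge0.64$. They satisfy $\Pr[f(B\cup R(y'))\ge\rho]\ge0.007$. So $y=(L_\zeta/20)y'$ has failure probability at most $\zeta/1000$. Also $y\le\kappa$, and $\pi\cdot y\le L_\zeta\,\pi\cdot y^*$ for the right guess. Put all the weight on the cheapest resulting configuration.

*Type (S).* Normalize the benchmark to a distribution, with mean price $\bar P$. Guess $P\in[(1+\eta)\bar P,(1+\eta)^2\bar P]$. By Markov's inequality, the sets of price at most $P$ have probability at least $\eta/2$.

Call an item *cheap* if its price is at most $\eta\delta P$. For a set of price at most $P$, sort its $\nu<1/(\eta\delta)$ other items by price. Round their prices up to multiples $P_1,\dots,P_\nu$ of $\eta^2\delta P$. Round the total price of its cheap items up to a multiple $P_0$ of $\eta P$. The *profile* $(P_0,\dots,P_\nu)$ has sum at most $(1+2\eta)P$.

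There are boundedly many profiles. Guess the most likely one and condition on it. Every item now has probability at most $\kappa_0=C/g_0$, where $C$ depends only on $\varepsilon$ and $\eta$.

Consider the polytope of sums $v^0+\dots+v^\nu$ with $v^l\in[0,\kappa_0]^{J'}$ such that:

* $v^0$ is supported on cheap items and $\pi\cdot v^0\le P_0$;
* for $l\ge1$, $v^l$ is supported on items of price at most $P_l$, and $v^l(J)\le1$.

It contains the marginal vector of the conditioned distribution. By (F2), continuous greedy finds a point of it with $F(\emptyset,\sum_l v^l)\ge\rho-2\varepsilon$.

Sample a configuration $(B,y)$ as follows. For each $l\ge1$, independently draw at most one item, with probabilities $v^l$, and put it in $B$. Then scan the items $j$ in order:

* if $f(j\mid B)>\delta$, add $j$ to $B$ with probability $1-e^{-v^0_j}$, and set $y_j=0$;
* otherwise set $y_j=v^0_j$.

The scan adds at most $1/\delta$ items, all cheap. So $|B|\le K$, and $f(j\mid B)\le\delta$ on the support of $y$. The price of $(B,y)$ is always at most $(1+3\eta)P\le(1+6\eta)\bar P$.

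The set $B\cup R(y)$ is distributed as the $\nu$ draws together with $R(v^0)$. A Poisson(1) number of draws from $v^l$ would produce $R(v^l)$, and the expected value is concave in the number of draws. Jensen's inequality, applied for each $l$, therefore gives $\mathbb E F(B,y)\ge\rho-2\varepsilon$. Hence $F(B,y)\ge\rho-3\varepsilon$ with probability at least $\varepsilon$.

An item has at most $K$ opportunities to enter $B$, each of conditional probability at most $\kappa_0$. Considering which of two items enters first,
$$\Pr[i,j\in B]\le K\kappa_0\big(\Pr[i\in B]+\Pr[j\in B]\big).$$
Take polynomially many samples, and let $e_i$ be the empirical frequency of $i\in B$. The empirical pair frequencies are then at most $K\kappa_0(e_i+e_j+1/n)$.

Retain the samples for which estimation certifies $F(B,y)\ge\rho-4\varepsilon$, including all those with $F(B,y)\ge\rho-3\varepsilon$. Reject the guess if less than an $\varepsilon/2$ fraction remains; the right guess is not rejected. For large $g_0$, the uniform distribution on the retained samples satisfies (1) with $w_i=(e_i+1/n)/(K+1)$.

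Take the cheapest such distribution over all guesses and scale it to weight $(1-6\eta)W$. Its price is at most $W\bar P$. ∎

## 5. Saving items

The next lemma frees a $\tau$ fraction of each dispensable item, while losing a much smaller fraction of the yield. For $0<\beta<1$ put $\zeta=\beta/(2b)$ and $L(\beta)=400b^3L_\zeta/\beta$.

**Lemma 5.** *Let $\tau\le1/L(\beta)$ and $g\ge g_0$. Let $\mathcal G$ be a family of at most $g$ bundles, with union $U$. Let $z\in[0,20/g_0]^J$ and $A\subseteq U$ satisfy*
$$F(O-a,z)\ge2/3\qquad\text{for all }O\in\mathcal G,\ a\in A\cap O.$$
*Then there are benchmarks of types (S) and (C), supported on $U\cup\operatorname{supp}z$, whose weights satisfy*
$$W_S\ge|\mathcal G|/2,\qquad W_S+W_C\le|\mathcal G|,\qquad W_S+(1-\zeta)W_C\ge|\mathcal G|-\beta\tau g.$$
*Their sparse load is at most $b\tau$, the load of (S) alone is at most $1$, and their total load is at most $\mathbf 1_U-\tau\mathbf 1_A+\tau L(\beta)gz$.*

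*Proof.* For $O\in\mathcal G$, let $C_O$ consist of the items whose increment in $O$ exceeds $\varepsilon/2$. Then $|C_O|\le b$. Greedily partition $D_O=O\setminus C_O$ into $b$ possibly empty parts, each of total increment at most $\varepsilon$. Removing one part from $O$ leaves value at least $1-\varepsilon$. Distribute weight $1-\tau|A\cap C_O|$ equally among these $b$ subsets of $O$. This defines (S).

Let $D=\bigcup D_O$, $L_0=200b/\beta$ and $v=(L_0/g)\mathbf 1_D$. By (F1) and (F2),
$$\sum_O\mathbb E f(D_O\mid R(v))\le g/L_0.$$
Call $O$ *regular* if its term is at most $0.01$. At most $\beta g/(2b)$ bundles are irregular.

Put $y^*=z+v$, which is at most $\kappa/L_\zeta$ for large $g_0$. For regular $O$ and $a\in A\cap C_O$,
$$F(C_O-a,y^*)\ge F(O-a,z)-0.01\ge0.65.$$
Give each such set $C_O-a$ weight $\tau$. This defines (C), with $W_C\le\tau bg$. The irregular bundles and the factor $1-\zeta$ each cost at most $\beta\tau g/2$, which gives the weight bounds.

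Apart from the term $W_CL_\zeta y^*$, the load is at most $1-\tau$ on $A\cap C_O$, at most $1$ on the rest of $C_O$, and at most $1-1/b$ on $D$. That term is at most $\tau L(\beta)gz+\mathbf 1_D/(2b)$. Since $\tau\le1/(2b)$, the load bound follows. ∎

## 6. Proof of Proposition 2

### 6.1 Constants

Put $\Lambda=10^6$, $L=L(1/2)$ and $\beta=\min\{1/(1200\Lambda),\,1/(500L)\}$. Choose $\tau\le1/L(\beta)$ so small that $\sigma:=3b\tau\le\varepsilon\beta/(2000b)$. Put
$$\lambda=\tau/10,\qquad\theta=\frac{\lambda\tau}{60\Lambda},\qquad I=\lceil800/\theta\rceil.$$
Then choose $1/\eta$, $1/\kappa$, $g_0$, $1/\delta'$ and $k_0$ in this order, each sufficiently large in terms of all earlier constants. All of them depend only on $\varepsilon$. In this section, constants hidden in $O(\cdot)$ are absolute.

### 6.2 Heavy items and pairs

Call $j$ *heavy* if $f(j)\ge1/3$ and *light* otherwise. Let $H$ be the set of heavy items. A *pair bundle* is a bundle that has exactly two heavy items, and in which these two form a good set.

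Let $k_1$ be the number of non-pair bundles with at most two heavy items. The heavy part of such a bundle is not good, so its light part has value above $1/3$. Put
$$k_2=\sum_O\max(0,|O\cap H|-2),\qquad k=k_1+k_2.$$
There are at most $k$ non-pair bundles, and they contain at most $3k$ heavy items. Guess $k_1$ and $k_2$.

If $k<k_0$, guess the heavy items of the non-pair bundles. Find a perfect matching of the other heavy items into good pairs. Serve the fewer than $k_0$ remaining players from the remaining items, using the $(\rho-\varepsilon)$-approximation of [5] for a constant number of players. From now on assume $k\ge k_0$.

Let $\psi(u)=F(\emptyset,u\mathbf 1_{J\setminus H})$. Concavity gives $\psi(u)-\psi(u/2)\ge u\psi'(u)/2$. By telescoping, for some $s=6k\cdot2^i$ with $0\le i<I$, the number $u=\theta/s$ satisfies $u\psi'(u)\le2/I$. Guess $s$ and put
$$z_0=(\theta/s)\mathbf 1_{J\setminus H}.$$
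Since $s\le6\cdot2^Ik$ and $\eta$ was chosen after $I$, errors of size $O(\eta s)$ are negligible compared with $\lambda\beta\tau k$. We may also assume $2g_0/\delta'\le\eta s$.

Call a pair bundle *tight* if its heavy items $a,a'$ satisfy $F(\{a,a'\},z_0)\ge0.99$, and *loose* otherwise. The light items of a loose bundle contribute more than $0.01$ to $\psi'(u)$. So there are at most $100\psi'(u)\le s/4$ loose bundles. Guess the number $p$ of tight bundles. Then
$$m-p\le s,\qquad|H|-2p\le s.$$

By sampling, construct a graph $G$ on $H$ that contains every pair $e$ with $F(e,z_0)\ge0.66$, and only pairs with $F(e,z_0)\ge0.64$. For a tight pair $a,a'$ and any other heavy $j$, submodularity gives
$$F(\{j,a\},z_0)+F(\{j,a'\},z_0)\ge0.99+1/3.$$
So every neighbourhood $N(j)$ contains an item of every tight pair. This also holds if $j$ belongs to that pair.

Consequently, any load vector that is at most $1$ and vanishes on the heavy items of tight bundles satisfies
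$$\operatorname{load}_j\le1\ \ (j\in J),\qquad\operatorname{load}(H)\le|H|-2p,\qquad\operatorname{load}(N(j))\le|N(j)|-p\ \ (j\in H).\tag{4}$$

We now compute two plans. The benchmark weights are determined by a bounded number of integers at most $n$, which we guess.

### 6.3 The first plan creates a reserve

By (F3), at most two items $a$ of a bundle $O$ have $f(O-a)<2/3$, and any such item is heavy. So we can choose a set $A$ consisting of all light items of the non-pair bundles and $k_2$ of their heavy items, with $f(O-a)\ge2/3$ for all $a\in A\cap O$.

Use the following benchmarks:

* those of Lemma 5 for the non-pair bundles, with $A,\beta,\tau$ as above, $g=k$ and $z=0$;
* the loose bundles, each of weight $1-\tau$, as type (S);
* their heavy pairs, each of weight $\tau$, as type (P);
* the vector $\tau\mathbf 1_{A\cup(J\setminus H)}$ as type (V), in the polytope of vectors $\tau r$ such that $r\in[0,1]^J$, $r=1$ on light items, and $r(H)=k_2$.

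Together they satisfy (4) and have sparse load at most $b\tau$. Lemma 4 gives a vector $r$ and a plan with four classes, of yield at least
$$m-p-\beta\tau k-O(\eta s).$$
If $\ell^1$ is its load, then $\ell^1+\tau r$ satisfies (4) up to $\eta$. Its sparse load is at most $\sigma$.

Put $z=20r/k$. Then $z\ge z_0$, and
$$F(\emptyset,z)\ge(1-e^{-10})/3\ge0.33.\tag{5}$$
Indeed, if $k_2\ge k/2$ then $z(H)\ge10$. Otherwise apply (F2) to the light part of a uniformly random bundle among those counted by $k_1$.

By sampling, compute a set $\Sigma$ that contains every $a$ with $F(\{a\},z)\ge0.65$, and only items with $F(\{a\},z)\ge0.64$. Call its elements *anchors*. Every tight pair contains an anchor, because (5) and submodularity give
$$F(\{a\},z)+F(\{a'\},z)\ge0.99+0.33.$$

### 6.4 The second plan handles bundles without anchors

If $z(\Sigma)>0.01$, put $k'=0$. Otherwise put $k'=\max(0,m-|\Sigma|)$. Fix $k'$ bundles without anchors and call them *exceptional*. None is tight, so $k'\le s$.

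The other $m-p-k'$ non-tight bundles, each of weight $1$, form a benchmark of type (S). We add benchmarks for the exceptional bundles, and compute a plan whose load $\ell^2$ is such that $\ell^2-\lambda\tau r/3$ satisfies (4) up to $\eta$. Its sparse load will be at most $\sigma$.

**Case A: $k'\ge2g_0$.** Let $z'$ be $z$ with its coordinates in $\Sigma$ set to zero. For every item $a$ of an exceptional bundle $O$, submodularity and (5) give
$$F(O-a,z')\ge1-\big(F(\{a\},z)-F(\emptyset,z)\big)-z(\Sigma)\ge0.67.$$
Apply Lemma 5 to the exceptional bundles, with all their items as $A$, with $g=k'$, vector $z'$, and with $1/2$ in place of $\beta$. In place of $\tau$ use
$$\tau'=\min\Big\{\tau,\ \frac{\lambda\tau k}{120Lk'}\Big\}.$$
Divide the resulting weights by $1-\tau'$. The load is then at most the indicator of the exceptional bundles plus $2\tau'Lk'z\le\lambda\tau r/3$. The sparse load is at most $2b\tau$.

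Apply Lemma 4, with $J'=J\setminus\Sigma$ for these two benchmarks. Their replacements avoid $\Sigma$, have weight at most $2k'$, and have yield at least
$$(1-6\eta)(1+\tau'/2)k'.\tag{6}$$

**Case B: $k'<2g_0$.** Each exceptional bundle $O_i$ has a subset $B_i$ of size at most $1/\delta'$ with $f(j\mid B_i)\le\delta'$ for all $j\in O_i$; it can be built greedily. Guess these subsets. Let $J_i$ consist of the items outside $\Sigma\cup\bigcup_lB_l$ with $f(j\mid B_i)\le\delta'$.

Run continuous greedy for time $1$ on all the functions $F(B_i,y_i)$ simultaneously, as in [5]. At each step, obtain the directions from Lemma 4, applied to the type (S) benchmark above together with the type (V) benchmarks $\mathbf 1_{O_i\setminus B_i}$. By (F2), these lie in the polytopes
$$\{v\in[0,1]^{J_i}:\nabla F(B_i,y_i)\cdot v\ge1-F(B_i,y_i)-\varepsilon/4\},$$
where the slack allows for estimation error.

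Average the answers over all steps. This gives one spread class and vectors $y_i$, supported on $J_i$, with $F(B_i,y_i)\ge\rho-\varepsilon$. Include the $y_i$ in the plan as requests.

### 6.5 Mixing and rounding

Take $\lambda$ times the first plan and $1-\lambda$ times the second. Add $\lfloor\theta k\rfloor$ requests $\Lambda z$ and $20s$ requests $\Lambda z_0$. The sets these requests receive are called *$z$-packets* and *$z_0$-packets*.

Each of the two kinds adds load at most $\lambda\tau r/3$. So the total load is at most
$$\lambda(\ell^1+\tau r)+(1-\lambda)(\ell^2-\lambda\tau r/3),$$
which satisfies (4) up to $\eta$. Multiply all weights and requests by $1-4\eta$. The hypotheses of Lemma 3 now hold, and we apply it.

For $v\in\{z,z_0\}$, call a $v$-packet $Z$ *universal* if $\mathbb E f(R(v)\mid Z)\le0.005$, where $R(v)$ is a fresh sample. A universal packet satisfies
$$f(S\cup Z)\ge F(S,v)-0.005\qquad\text{for every }S\subseteq J.\tag{7}$$
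Thus a universal $z_0$-packet makes every edge of $G$ good, and a universal $z$-packet makes every anchor good. Since $0.635>\rho$, there is room to test universality by sampling.

By Lemma 3(c) and (F1)–(F3), the mean of $\mathbb E f(R(v)\mid Z)$ over $Z$ is at most $2/\Lambda+\sigma\le3\cdot10^{-6}$. So a packet fails to be universal with probability at most $0.0006$. If $z(\Sigma)>0.01$, a $z$-packet lacks an anchor with probability at most $e^{-\Lambda/200}+\sigma$.

In Case B, add $B_i$ to the set received by the request $y_i$. By (F1), the scaled request still has $F$-value at least $\rho-2\varepsilon$. By (F3), Lemma 3(c) and Chebyshev's inequality, the resulting set fails to be good with probability at most $(b+1)\delta'/\varepsilon^2$. Discard every other output set that meets some $B_i$. There are at most $\eta s$ of these.

Call $j\in H$ *bad* if the bound of Lemma 3(b) fails for $N(j)$. By Markov's inequality and a union bound, the following all hold with probability greater than $1/2$, with counts taken before discarding.

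1. Lemma 3(a) holds for all classes, and Lemma 3(b) holds for $H$.
2. At most $100\eta|H|$ vertices are bad.
3. At least half of the packets of each kind are universal. If $z(\Sigma)>0.01$, at least half of the $z$-packets are universal and contain an anchor.
4. In Case B, all $k'$ sets built from the $B_i$ are good.

Assume these events.

### 6.6 Serving almost $p$ players with pairs

Let $U$ be the set of heavy items that lie in no output set and no $B_i$. By (4), $|U|\ge2p-3\eta s$, and every vertex that is not bad has at least $p-3\eta s$ neighbours in $U$.

If $p\le10s$, there are only $O(\eta s)$ bad vertices, and we delete them from $U$. In either case $|H\setminus U|\le2s$. If $p>10s$, every vertex therefore has at least $p-2s\ge0.8p$ neighbours in $U$, which exceeds the number of bad vertices.

Choose an integer $p'=p-O(\eta s)$, with $p'\le p$, such that $|U|\ge2p'$ and every vertex that is not bad has at least $p'$ neighbours in $U$. Start with a maximum matching $M$ of good pairs inside $U$. The tight bundles show that $|M|\ge p-2s$.

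While $|M|<p'$, take two unmatched vertices $i,j\in U$ and enlarge $M$ as follows.

* If at any point two unmatched vertices of $U$ are adjacent in $G$, add that edge and end the round. Otherwise all neighbours in $U$ of unmatched vertices are matched.
* If $i$ is bad, it has a neighbour $a$ whose mate $a'$ is not bad. Replace $aa'$ by $ia$, and continue with $a'$ in place of $i$. Do the same for $j$.
* Now the degrees of $i$ and $j$ in $U$ sum to at least $2p'>2|M|$. So some $aa'\in M$ receives at least three edges from $\{i,j\}$. After renaming, $ia$ and $ja'$ are edges of $G$. Replace $aa'$ by these two.

There are at most $2s$ rounds, each introducing at most four edges of $G$. At least $10s-\eta s\ge8s$ universal $z_0$-packets are available. Adding one to each new edge gives at least $p'$ disjoint good sets.

### 6.7 Serving everyone

Let $\mathcal A$ consist of these sets, the good sets of all classes, and the sets built from the $B_i$. Put $\Delta=\tau'k'/2$ in Case A and $\Delta=0$ in Case B. Adding the yields gives
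$$|\mathcal A|\ge m-\lambda\beta\tau k+(1-\lambda)\Delta-O(\eta s).\tag{8}$$

Suppose we are in Case A with $\tau'<\tau$. Then $(1-\lambda)\Delta\ge\lambda\tau k/(250L)\ge2\lambda\beta\tau k$. So $|\mathcal A|\ge m$ and we are done.

In all other cases, at least $k'$ members of $\mathcal A$ contain no anchor. In Case B these are the sets built from the $B_i$. In Case A with $\tau'=\tau$, (6) and $k'\ge1/\kappa$ show that the two exceptional classes supply at least
$$(1-\lambda)(1+\tau/2)k'-O(\eta k')\ge k'$$
good sets.

Since $\lambda\beta\tau\le\theta/20$, (8) shows that the deficit $d=m-|\mathcal A|$ is at most $\theta k/10$. Assume $d>0$. At least $\theta k/3\ge3d$ universal $z$-packets are still unused.

By (7), a universal $z$-packet that contains an anchor is itself good. If there are $d$ such packets, we are done. This covers the case $z(\Sigma)>0.01$.

Otherwise $|\Sigma|\ge m-k'$, and we have $2d$ universal $z$-packets without anchors. Discard all other packets. While $|\mathcal A|<m$, do the following.

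* If some anchor lies in no member of $\mathcal A$, add a new set consisting of that anchor and one packet.
* Otherwise all anchors lie in at most $|\mathcal A|-k'<m-k'\le|\Sigma|$ members of $\mathcal A$. So some member contains two anchors. Replace it by two sets, each consisting of one of these anchors and one packet.

By (7), the new sets are good. Each step increases $|\mathcal A|$ by one, uses at most two packets, and leaves the members without anchors untouched. After $d$ steps we have $m$ disjoint good sets.

Every step takes polynomial time for fixed $\varepsilon$, and there are polynomially many guesses. This proves Proposition 2 and Theorem 1. ∎

## References

1. S. Arora, E. Hazan, S. Kale. The multiplicative weights update method: a meta-algorithm and applications. *Theory of Computing*, 2012.
2. G. Ben Uziahu, U. Feige. On fair allocation of indivisible goods to submodular agents. Preprint, 2023.
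3. K. Boehmer. Submodular max-min allocation under identical valuations. SWAT 2026; arXiv:2604.12417.
4. C. Chekuri, P. Kulkarni, R. Mehta, J. Vondrák. Cycle cancellation for submodular fractional allocations and applications. arXiv:2511.21099.
5. C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
6. M. Ghodsi, M. Hajiaghayi, M. Seddighin, S. Seddighin, H. Yami. Fair allocation of indivisible goods: improvements and generalizations. EC 2018.
7. J. Kahn. A linear programming perspective on the Frankl–Rödl–Pippenger theorem. *Random Structures & Algorithms*, 1996.
8. S. Khot, R. Lipton, E. Markakis, A. Mehta. Inapproximability results for combinatorial auctions with submodular utility functions. *Algorithmica*, 2008.
9. D. Kleitman, K. Winston. On the number of graphs without 4-cycles. *Discrete Mathematics*, 1982.
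10. A. Krause, R. Rajagopal, A. Gupta, C. Guestrin. Simultaneous placement and scheduling of sensors. IPSN 2009.
11. O. Lanford. Time evolution of large classical systems. *Lecture Notes in Physics* 38, 1975.
12. V. Mirrokni, M. Schapira, J. Vondrák. Tight information-theoretic lower bounds for welfare maximization in combinatorial auctions. EC 2008.
13. V. Rödl, A. Ruciński, E. Szemerédi. A Dirac-type theorem for 3-uniform hypergraphs. *Combinatorics, Probability and Computing*, 2006.
14. J. Spencer. Asymptotic packing via a branching process. *Random Structures & Algorithms*, 1995.
15. J. Vondrák. Optimal approximation for the submodular welfare problem in the value oracle model. STOC 2008.
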